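# Lagrangian connected sums in $\mathbb C^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $T^3\# T^3$ has no Lagrangian embedding in $\mathbb C^3$, and neither does any connected sum of two closed orientable hyperbolic three-manifolds. We also determine which closed orientable three-manifolds with $b_1\le 2$ have such an embedding. No monotonicity or Maslov class hypothesis is made. The main new ingredient is a Freiheitssatz for certain one-relator quotients of group algebras, which produces an unobstructed local system of infinite rank.

## 1. Introduction

Which closed, connected, orientable three-manifolds $L$ are Lagrangian submanifolds of $\mathbb C^3$? The following results are known.

* Gromov [G] showed that $b_1(L)>0$.
* Fukaya [F] and Irie [I2] showed that a *prime* $L$ embeds if and only if $L\cong S^1\times\Sigma_g$.
* Damian [D] and Evans–Kędra [EK] showed that a *monotone* Lagrangian is a product $S^1\times \Sigma_g$.
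* Ekholm, Eliashberg, Murphy and Smith [EEMS] showed that every $L$ with an $S^1\times S^2$ summand embeds.

This leaves connected sums without an $S^1\times S^2$ summand; see [F, Problem 11.1], [Sm, Question 2.1] and [EK, Question 5]. Li [L2] recently excluded connected sums of aspherical spin manifolds in *even* dimensions. In dimension three, [L1] lists $T^3\#T^3$ and sums of hyperbolic manifolds as wide open.

**Theorem A.** *Let $L\subset\mathbb C^3$ be a closed connected orientable Lagrangian with no $S^1\times S^2$ summand. Suppose that at most two prime summands of $L$ have positive first Betti number. Then $L\cong (S^1\times\Sigma_g)\#M$, where $g\geq1$ and $M$ is a rational homology sphere.*

Together with [EEMS], this gives the following. All manifolds are closed, connected and orientable.

**Corollary B.**

1. *If $L_1,L_2$ are prime with $b_1(L_i)>0$, then $L_1\#L_2$ has a Lagrangian embedding in $\mathbb C^3$ if and only if some $L_i$ is $S^1\times S^2$. In particular $T^3\#T^3$ has none.*
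2. *No connected sum of two hyperbolic three-manifolds has a Lagrangian embedding in $\mathbb C^3$.*
3. *A three-manifold with $b_1\le2$ has a Lagrangian embedding in $\mathbb C^3$ if and only if it has an $S^1\times S^2$ summand.*

Two cases of the classification are not settled here: three or more aspherical summands with $b_1>0$, and whether $M$ in Theorem A must be $S^3$.

**Method.** Damian's proof uses Floer theory with coefficients in the regular representation of $\pi_1L$. Without monotonicity, discs of Maslov index zero can obstruct local systems. Following an idea of Abouzaid and Li [L1], we view the discs as deforming the algebra of chains on the based loop space (§2).

To leading order, the separating sphere then imposes one relation $r=0$ on the group algebra, and $r$ has a special form (§5). We construct a division ring $\mathcal D$ in which $r=0$ holds transversally (§§3–4). The local system with fibre $\mathcal D$ is unobstructed and has nonzero Floer cohomology, which contradicts displaceability.

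**Conventions.** The ground field is $\mathbb R$. For a vector space $V$, let $\widehat V$ be the space of series $\sum_{\lambda\ge0}T^\lambda v_\lambda$ with finitely many terms below any given exponent. The *order* of a series is its least exponent. Our inductions on the order converge because the exponents stay in a fixed closed discrete set that is bounded below. Groups act on bimodules by conjugation.

## 2. The input from holomorphic discs

Let $L$ be as in Theorem A. By Gromov's theorem, $L=Y\#M$, where $M$ is a rational homology sphere and $Y=Y_1$ or $Y=Y_1\#Y_2$. Each $Y_i$ is irreducible with $b_1>0$, hence aspherical. Put
$$G_i=\pi_1Y_i,\quad G=\pi_1Y,\quad F_i=\mathbb RG_i,\quad F=\mathbb RG,\quad \Gamma=H_1(L;\mathbb Z)/\text{torsion}.$$
Area and Maslov index give homomorphisms $\omega:\Gamma\to\mathbb R$ and $\mu:\Gamma\to2\mathbb Z$. After moving $L$ by a small closed one-form, we may assume that **$\omega$ is injective**.

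Let $\mathcal A=H_*(\Omega Y)$ be the minimal $A_\infty$ model of $C_*(\Omega Y)$, so that $\mathcal A_0=F$. It has a second grading by $\Gamma$, called the *weight*. We use the standard natural isomorphism
$$HH^*(\mathcal A;N)\cong H^*(Y;N)\tag{1}$$
for (dg) bimodules $N$. In particular $HH^p(\mathcal A;\mathcal A)=0$ for $p>3$. The $k$-ary part of a Hochschild cochain of degree $p$ raises homological degree by $k-p$.

**Proposition 2.1.** *There are series $m=\sum_{a\in\Gamma}T^{\omega(a)}m^a$, $y=\sum T^{\omega(a)}y^a$ and $z=\sum T^{\omega(a)}z^a$ of Hochschild cochains of $\mathcal A$, each with finitely many terms below any exponent, such that:*

1. *$m^a,y^a,z^a$ have weight $a$ and degrees $2-\mu(a)$, $-1-\mu(a)$, $-\mu(a)$ respectively;*
2. *$[m,m]=0$ and $[m,y]=z$;*
3. *$m^0$ is the $A_\infty$ structure of $\mathcal A$, and every other nonzero $m^a$ has $\omega(a)>0$ and $\mu(a)\geq0$;*
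4. *$z$ has order $0$, and the $0$-ary part of $z^0$ is a unit of $F$.*

*Proof.* We derive this from Irie's chain-level theorem.

*Irie's theorem.* Let $\mathcal L_{k+1}(a)$ be the space of Moore loops in $L$ of class $a$, with a base point and $k$ further marked points. A de Rham chain $(U,\varphi,\eta)$ consists of a smooth family $\varphi:U\to \mathcal L_{k+1}(a)$, with $\mathrm{ev}_0\circ\varphi$ a submersion, and a compactly supported form $\eta$ on $U$. The complexes
$$\mathcal O(k)=\bigoplus_aC^{dR}_{*+3}(\mathcal L_{k+1}(a))$$
form a nonsymmetric dg operad, and so have a Gerstenhaber bracket. Forgetting marked points identifies each $H_*\mathcal O(k)$ with the shifted homology of the free loop space [I2, §4].

By [I2, Theorem 5.1] there are $x,y,z$ with components $x(a,k),y(a,k),z(a,k)\in\mathcal O(k)$ of degrees $\mu(a)+k-2$, $\mu(a)+k+1$ and $\mu(a)+k$. They involve finitely many $a$ below any area, and they satisfy
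$$\partial x-\tfrac12[x,x]=0,\qquad \partial y-[x,y]=z.$$
For $a\ne0$, the components $x(a,k)$ and $z(a,k)$ vanish unless $\omega(a)>0$. Moreover $x(0,0)=x(0,1)=0$, and $x(0,2)$ and $z(0,0)$ are cycles representing $\pm[L]$, the class of constant loops.

*Normalizing at area zero.* Constant Moore loops form the spaces $L\times\mathbb R_{>0}^{k+1}$. Since the second factor is contractible, there is a Maurer–Cartan element $x^c$ in arities $\ge2$, made of chains $[L]\times(\cdot)$, with $x^c(2)$ homologous to $x(0,2)$. We claim that a gauge transformation makes $x(0,\cdot)=x^c$.

In arity two this is immediate. Suppose the two elements agree in arities below $k$, where $k\ge3$. Their difference in arity $k$ gives a cocycle of the complex $(H_*\mathcal O(\bullet),[x^c(2),\cdot])$. This complex comes from a constant cosimplicial vector space, so it is exact in positive arity. The difference is therefore $\partial\xi_k+[x^c(2),\xi_{k-1}]$ with $\partial\xi_{k-1}=0$, and a gauge transformation removes it. The process converges by arity and preserves the properties listed above.

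*Acting on forms.* Let $\mathcal V$ be a flat graded bundle on $L$, of any rank. The operad $\mathcal O$ acts on $\Omega^*(L;\operatorname{End}\mathcal V)$, whose forms locally take values in finite-dimensional subspaces, by
$$(U,\varphi,\eta)(\alpha_1,\dots,\alpha_k)=\pm(\mathrm{ev}_0)_!\big(\eta\wedge P_0\,\mathrm{ev}_1^*\alpha_1\,P_1\cdots \mathrm{ev}_k^*\alpha_k\,P_k\big).$$
Here the $P_j$ are the parallel transports along the arcs between marked points. They are locally constant in flat trivializations. So the operad identities follow, as in the scalar case [I1], from Stokes' theorem, base change and the projection formula. Up to sign, $x^c$ acts as the wedge product, with no higher operations, and $z(0,0)$ acts as $1$.

*Passing to based loops.* Pull back, along the collapse map $L\to Y$, the dg local system of chains on the fibres of the path fibration of $Y$. It is represented by a flat graded bundle $\mathcal V$ with fibre $H_*(\Omega Y)$, together with a twisting form $\kappa\in\Omega^{\ge2}(L;\operatorname{End}\mathcal V)$ of weight zero satisfying $d\kappa+\kappa^2=0$. One obtains $\kappa$ by induction on the Postnikov tower; compare [BS, CHL].

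Let $A$ be the dg algebra of $\operatorname{End}\mathcal V$-valued forms with differential $d+[\kappa,\cdot]$, using only finite sums of homogeneous endomorphisms. It computes the derived endomorphisms of this local system. The collapse map is a cohomology isomorphism for all coefficients pulled back from $Y$, and the local system on $Y$ is the free $C_*(\Omega Y)$-module. Hence $A\simeq C_*(\Omega Y)$, with a suitable convention for the order of concatenation.

Twist all cochains by inserting $\kappa$ in all possible ways. For fixed weight and arity these sums are finite, since each insertion raises the form degree of the output by at least one. This gives $m,y,z$ on $A$. The $0$-ary part of $z^0$ is $\pm1$ plus forms of positive degree, so it is invertible.

The Hochschild dg Lie algebra is invariant, up to $L_\infty$ quasi-isomorphism, under quasi-isomorphisms of algebras [K], compatibly with weights. So the data transfer to $\mathcal A$.

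*Removing negative Maslov index.* Take a nonzero $m^a$ with $\mu(a)<0$ and $\omega(a)$ minimal. The weight $a$ part of $[m,m]=0$ says that $m^a$ is a cocycle. Its degree is at least $4$, so it is exact, and a gauge transformation removes it. Induction on the order completes the proof. ∎

## 3. Division rings of three-manifold groups

In this section $G$ is $G_i$ or $G_1*G_2$. By [KL] and [Lin], the division closure $D_G$ of $\mathbb RG$ in the algebra of affiliated operators is a division ring. We use these standard facts ([Lin], [Lü, Ch. 10]).

* The construction is compatible with subgroups and directed unions.
* If $N\lhd H$ has finite or cyclic quotient, then $D_H$ is the Ore localization of the crossed product $D_N*(H/N)=D_N\otimes_{\mathbb RN}\mathbb RH$.
* If $H$ is free, then $D_H$ is a universal localization of the hereditary ring $\mathbb RH$. Hence $\operatorname{Tor}_1^{\mathbb RH}(D_H,D_H)=0$ [S, Ch. 4].

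The argument for (b) below is modelled on [HL].

**Proposition 3.1.** *(a) $\operatorname{Tor}_j^{\mathbb RG}(D_G,D_G)=0$ for $j\geq1$.*

*(b) A square matrix over $\mathbb RG$ with invertible augmentation is invertible over $D_G$.*

*Proof.* Choose a surjection $G\to\mathbb Z$ that is nontrivial on each free factor. Its kernel $N$ has cohomological dimension at most $2$. By [KL, Theorem 1.1], every finitely generated $H\le N$ is virtually free-by-cyclic.

(a) Consider the property
$$\operatorname{Tor}_{\ge2}^{\mathbb RH}(D_H,-)=0\quad\text{and}\quad \operatorname{Tor}_1^{\mathbb RH}(D_H,D_H)=0.\tag{2}$$
It holds for free groups and passes to directed unions. It passes to finite and cyclic extensions by Shapiro's lemma and flatness of Ore localization. So it holds for all the groups $H$ above, for $N$, and for $G$.

(b) First let $X$ be such an $n\times n$ matrix over $\mathbb RH$, with $H\le N$ finitely generated. Write $D_H\otimes_{\mathbb RH}\operatorname{coker}X=D_H^{\,c}$. Let $Q\subset D_H^{\,c}$ be the image of $\operatorname{coker}X$, and let $P=\ker(\mathbb RH^n\to Q)$. By (2), $\operatorname{Tor}_1(D_H,Q)=0$. Hence $D_H\otimes_{\mathbb RH} P$ has dimension $n-c$.

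Choose $H'\le H$ of finite index, with a free normal subgroup $\Phi$ and cyclic quotient. Clearing denominators embeds $Q$ in a free $D_\Phi*(H'/\Phi)$-module. That module has projective dimension at most $1$ over $\mathbb RH'$, a ring of global dimension at most $2$. So $Q$ has projective dimension at most $1$ over $\mathbb RH'$, and by averaging also over $\mathbb RH$.

Thus $P$ is a summand of a free module. Since $D_H\otimes_{\mathbb RH} P$ is finite-dimensional, $P$ involves only finitely many coordinates, so it is finitely generated. It is stably free by the Farrell–Jones theorem for three-manifold groups [BFL]. Therefore $\mathbb R\otimes_{\mathbb RH}P$ also has dimension $n-c$. But this space surjects onto $\mathbb R^n$, because $\mathbb R\otimes_{\mathbb RH}Q=0$. So $c=0$, which proves (b) for $N$.

Now let $X$ be such a matrix over $\mathbb RG=\mathbb RN[t^{\pm1};\sigma]$. We may assume it is polynomial in $t$. Its image over $\mathbb R[t]$ has nonzero determinant. On polynomial row vectors of bounded degree, $v\mapsto vX$ is therefore given by a matrix over $\mathbb RN$ with injective augmentation. By (b) for $N$, applied to a maximal minor, this matrix is injective over $D_N$. So $X$ is injective over $D_N[t;\sigma]$, and hence invertible over $D_G$. ∎

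The universal localization of an augmented algebra at all matrices with invertible augmentation is a local ring with residue field $\mathbb R$ [C, Ch. 7]. By (b), its image for $\mathbb RG$ is a **local ring** $R_G$ with $\mathbb RG\subset R_G\subset D_G$.

## 4. A Freiheitssatz

Now let $G=G_1*G_2$ and $D_i=D_{G_i}$. The algebra $F=F_1*F_2$ is the direct sum of $\mathbb R$ and the alternating tensor products of the two augmentation ideals. The number of tensor factors is the *length*. Let $F_{ij}$ be the sum of the products that start with type $i$ and end with type $j$.

Let $\Theta:F\to F\otimes F$ be the derivation, for the outer bimodule structure, defined by
$$\Theta|_{F_1}=0,\qquad \Theta(b)=b\otimes1-1\otimes b\quad(b\in F_2).$$

**Theorem 4.1.** *Let $r=w-w'$, where $w\in F_{12}$ and $w'\in F_{21}$ are nonzero and their shortest nonzero components have the same length. Then there is a division $\mathbb R$-algebra $\mathcal D$, generated by copies of $D_1$ and $D_2$, in which $r=0$ and for which the sequence*
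$$0\to\mathcal D\otimes\mathcal D\xrightarrow{\ h\ }\mathcal D\otimes\mathcal D\xrightarrow{\ \pi\ }(\mathcal D\otimes_{D_1}\mathcal D)\oplus(\mathcal D\otimes_{D_2}\mathcal D)\tag{3}$$
*is exact. Here $h(a\otimes b)=a\,\Theta(r)\,b$, and $\pi$ is the pair of projections.*

We build the rank function of $\mathcal D$ from an Euler characteristic. The construction borrows from Hrushovski's predimensions [H] and from the theory of Sylvester rank functions [S]. The key bound (6) is a linear analogue of the $W$-cycles inequality for one-relator groups [HW, LW].

### 4.1. A local ring

Let $R_i=R_{G_i}$, with maximal ideal $I_i$, and let $P=R_1*R_2\supset F$. Let $R$ be the universal localization of $P$ at the matrices with invertible augmentation. It is local, with maximal ideal $I$, and it maps to $R_G\subset D_G$. The derivation $\Theta$ extends to $P$ by the same formulas, and then to the localization $R$.

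**Lemma 4.2.** *Neither $w$ nor $w'$ lies in $RrR$.*

*Proof.* Let $n$ be the common shortest length, and let $w_n,w'_n$ be the components of that length. The quotient of $P$ by the ideal of words of length $>n$ is local, so $R$ maps to it. There the ideal generated by $r$ is
$$\mathbb R(w_n-w'_n)+(I_1w_nR_2+w_nI_2)+(I_2w'_nR_1+w'_nI_1).$$
If it contains $w_n$ or $w'_n$, then $w_n$ lies in the first bracket or $w'_n$ lies in the second. By symmetry, assume the former.

Let $U\subset I_1$ be the smallest subspace with $w_n\in U\otimes\cdots$. By Nakayama's lemma $U\not\subset I_1U$. Contract the first tensor factor with a functional that kills $I_1U$ but not $U$. Then $w_n$ becomes an element $\bar w\neq0$ with $\bar w\in\bar wI_2$. This is impossible, since $1-I_2$ consists of units. ∎

### 4.2. Configurations

A *configuration* consists of:

* a left $R$-module $Q$;
* $R_i$-linear maps $Q\to V_i$ to $D_i$-vector spaces, for $i=1,2$;
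* a finite-dimensional real subspace $C\subset Q$ with $rC=0$.

A submodule $N$ becomes a configuration using $V_i$ and $C\cap N$. The quotient $Q/N$ becomes one using $V_i/D_iN$ and the image of $C$.

Below, $E$ and $S$ always denote finite-dimensional real subspaces of $Q$. Let $q_i(E)=\dim_{D_i}D_iE$, computed in $V_i$, and put
$$\chi(E)=q_1(E)+q_2(E)-\dim E,\qquad \delta(Q)=\dim C+\liminf_E\chi(E).$$
The lower limit is over the directed set of all $E$. Call $Q$ *positive* if $\delta(N)\ge1$ for every nonzero submodule $N$.

**Lemma 4.3.** *(a) If $\delta(N)\le a$ and $\delta(Q/N)\le b$ for integers $a,b$, then $\delta(Q)\le a+b$.*

*(b) If $\delta(Q)\ge a$ and $\delta(Q')\ge b$, then $\delta(Q\oplus Q')\ge a+b$.*

*(c) Every $Q$ has a positive quotient $\bar Q$, possibly zero, with $\delta(\bar Q)\geq\delta(Q)$.*

*Proof.* (a) Lift $\bar E\subset Q/N$ isomorphically to $E'\subset Q$. Let $E''\subset N$ be so large that $D_iE'\cap D_iN\subset D_iE''$ for both $i$. Then $\chi(E'\oplus E'')=\chi(\bar E)+\chi(E'')$. As $\bar E$ and $E''$ run through cofinal families, so does $E'\oplus E''$.

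(b) We have $\chi(E)\ge\chi(E\cap Q)+\chi(\mathrm{pr}_{Q'}E)$.

(c) The submodules with $\delta\le0$ are closed under unions of chains. Divide by a maximal one and apply (a). ∎

Put $E_i=E\cap I_iE$ and $Z_i=\ker(R_i\otimes E\to Q)$. Let $Z(E)=RZ_1+RZ_2\subset R\otimes E$. Since $R\otimes_PQ=Q$, we have
$$\textstyle\bigcup_EZ(E)=\ker(R\otimes Q\to Q).\tag{4}$$

Each $c\in E_i$ has a *pivot*, meaning an element $z_c\in Z_i$ congruent to $1\otimes c$ modulo $I_i\otimes E$. Suppose $E=X\oplus X'$ with $X\subset E_i$. Since $R_i$ is local, the pivots of a basis of $X$, together with a basis of $X'$, form a basis of $R_i\otimes E$. Consequently $q_i(E)=q_i(X')$, and $Z_i$ is generated by these pivots and $Z_i\cap(R_i\otimes X')$.

Call $E$ *tight over $S$* if $E=S+E_1+E_2$. The preceding paragraph gives
$$q_1(E)\le\dim E/E_1,\qquad q_2(E)\le q_2(S)+\dim E/(S+E_2).$$
For tight $E$ it follows that
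$$\chi(E)\le q_2(S)-\dim\big(E_1\cap(S+E_2)\big).\tag{5}$$
For all large $E$ we also have $wC=w'C\subset E_1\cap E_2$.

**Lemma 4.4.** *If $Q=RS$, the subspaces tight over $S$ are cofinal.*

*Proof.* Sums of tight subspaces are tight. Their union $Q'$ is a $P$-submodule containing $S$. Suppose $(1-X)u=v$, where $X$ is a matrix over the augmentation ideal of $P$ and the entries of $v$ lie in a tight subspace. Add to that subspace the entries $u_j$, and the vectors $pu_j$ for all suffixes $p$ of the alternating words in $X$. The result is tight, because $u=v+Xu$. So $Q'$ is an $R$-submodule, and $Q'=Q$. ∎

**Lemma 4.5.** *Let $v\in Q$ and $0\ne S\subset R_2v$. Suppose that $N=RS$ is positive and that $w$ is injective on $C\cap N$. If $\sum u_js_jv=0$ with $u_j\in R$, $s_j\in R_2$ and $s_jv\in S$, then $\sum u_js_j\in RrR$.*

*Proof.* Let $f_1,\dots,f_n$ be a basis of $C\cap N$, and let $E\subset N$ be large and tight over $S$. Positivity and (5) give
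$$1-n\le\chi(E)\le q_2(S)-\dim\big(E_1\cap(S+E_2)\big)\le1-n.$$
So equality holds here and in both estimates leading to (5). This has three consequences.

* We have $q_2(S)=1$, so the map $s\mapsto sv$ is injective on $R_2$.
* The $wf_l$ form a basis of $E_1\cap(S+E_2)$. Write $E_1=\langle wf_l\rangle\oplus X_1$ and $S+E_2=S\oplus X_2$ with $X_2\subset E_2$. Then $E=S\oplus X_1\oplus X_2$.
* The module $Z_1$ is generated by pivots for $X_1$ and pivots $z_l$ for the $wf_l$. The module $Z_2$ is generated by pivots for $X_2$ and by $Z_2\cap(R_2\otimes S)$.

The pivots for $X_1$ and $X_2$, together with a basis of $S$, form a basis of $R\otimes E$. Define an $R$-linear map $\lambda:R\otimes E\to R$ by killing these pivots and setting $\lambda(1\otimes sv)=s$. Then $\lambda(Z_2)=0$, and the left ideal $K=\lambda(Z(E))$ is generated by the $\lambda(z_l)$.

Write $w=\sum\alpha_jp_j$ with $\alpha_j\in I_1$, and take $z_l=1\otimes wf_l-\sum\alpha_j\otimes p_jf_l$. By (4), for large $E$ we have
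$$w\otimes f_l-1\otimes wf_l\in -z_l+IZ(E).$$
In the same way,
$$w'\otimes f_l-1\otimes w'f_l\in Z_2+IZ(E).$$
Subtracting and applying $\lambda$ gives $r\,\lambda(1\otimes f_l)\in-\lambda(z_l)+IK$. By Nakayama's lemma, the elements $r\,\lambda(1\otimes f_l)$ generate $K$. So $K\subset RrR$.

Finally, (4) gives $\sum u_j\otimes s_jv\in Z(E)$ for large $E$. Applying $\lambda$ proves the lemma. ∎

**Lemma 4.6.** *On a positive configuration, every $u\in R\setminus RrR$ acts injectively.*

*Proof.* We use induction on $\dim C$. By Lemma 4.5 with $S=\mathbb Rv$, it suffices to show that $w$ is injective on $C$. Suppose $0\ne f\in C$ and $wf=0$. Then also $w'f=0$.

If $I_1f=I_2f=0$, then $\mathbb Rf$ is a submodule with $\delta=1-1=0$. This contradicts positivity. By symmetry, we may therefore assume $I_2f\ne0$.

Write $w=\sum p_j\beta_j$ with $\beta_j\in I_2$, and choose a nonzero $S\subset I_2f$ containing all the $\beta_jf$. The positive configuration $RS$ lies in $If$, so it does not contain $f$. By induction and Lemma 4.2, $w$ is injective on it. Now apply Lemma 4.5 to the relation $\sum p_j\beta_jf=0$. It gives $w\in RrR$, contradicting Lemma 4.2. ∎

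Passing to a positive quotient, and using (5) and its mirror image, we obtain
$$Q=RS\quad\Longrightarrow\quad\delta(Q)\le\min\{q_1(S),q_2(S)\}.\tag{6}$$

### 4.3. Proof of Theorem 4.1

For a finitely presented $R$-module $M$, let $\rho(M)$ be the maximum of $\delta(Q)$ over all configurations whose module is a quotient of $M$. By (6), this is a nonnegative integer. By Lemma 4.3, $\rho$ is additive on direct sums, and
$$\rho(M_3)\le\rho(M_2)\le\rho(M_1)+\rho(M_3)$$
whenever $M_1\to M_2\to M_3\to0$ is exact.

For a division algebra $\mathcal U$ containing $D_1$ and $D_2$, consider the map
$$\pi_E:\mathcal U\otimes E\to(\mathcal U\otimes_{D_1}D_1E)\oplus(\mathcal U\otimes_{D_2}D_2E).$$
It satisfies $\chi(E)=\dim\operatorname{coker}\pi_E-\dim\ker\pi_E$.

*Induced modules.* We claim that for a finitely presented $R_i$-module $M$,
$$\rho(R\otimes_{R_i}M)=\dim_{D_i}D_i\otimes_{R_i}M.\tag{7}$$
The inequality $\le$ follows from (6).

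For $\ge$, we may assume $i=1$. Take $Q=R\otimes_{R_1}M$, with $V_j=D_j\otimes_{R_j}Q$ and $C=0$, and take $\mathcal U=D_G$. The rule $a\otimes(u\otimes v)\mapsto a\,\Theta(u)v$ defines an endomorphism of $\mathcal U\otimes Q$. On $b\otimes q-1\otimes bq$ it acts as $0$ if $b\in R_1$, and as $-1$ if $b\in R_2$. So the kernels of the two maps $\mathcal U\otimes Q\to\mathcal U\otimes_{R_j}Q$ meet trivially, and $\pi_E$ is injective. For large $E$, its cokernel surjects onto $\mathcal U\otimes_RQ$. This proves (7).

*The division ring.* In particular $\rho(R)=1$, so $\rho$ is an integer-valued Sylvester module rank function. By Malcolmson's theorem ([M], [S, Ch. 7]), there is a division ring $\mathcal D$, generated by an image of $R$, with $\rho(M)=\dim_{\mathcal D}\mathcal D\otimes_RM$. Such a division ring is determined by its rank function. So by (7), the image of $R_i$ generates a copy of $D_i$.

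Give $R$ the configuration structure just used. Then $\delta(R)=1$, and $\delta(Rr)\le1$ by (6). Hence $\delta(R/Rr)\ge0$. Taking $C=\mathbb R\cdot1$ in this quotient gives $\rho(R/Rr)=1$. Thus $r=0$ in $\mathcal D$.

By Lemmas 4.2 and 4.6, $\rho(R/Rw')=0$. Thus $w'\ne0$ in $\mathcal D$.

*Injectivity of $h$.* We have $\Theta(r)\equiv1\otimes w'$ modulo $I\otimes R$. Let $f_l$ be elements of an $R$-module $Q$ such that the $w'f_l$ are linearly independent over $\mathbb R$. Since $R$ is local, the $\Theta(r)f_l$ are part of a basis of some $R\otimes E$. They are therefore $\mathcal D$-independent in $\mathcal D\otimes Q$. Taking $Q=\mathcal D$ shows that $h$ is injective.

*Exactness in the middle.* For $u\in R$ we have
$$\pi\Theta(u)=(u\otimes1-1\otimes u,\ 0),\tag{8}$$
because both sides are derivations that agree on $R_1$ and $R_2$. Hence $\pi h=0$.

Let $\xi\in\ker\pi$. Write $\mathcal D$ as a filtered colimit of finitely presented $R$-modules. We obtain such a module $M\to\mathcal D$, and a lift $\tilde\xi\in\mathcal D\otimes M$ that vanishes in both $\mathcal D\otimes_{R_i}M$.

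Choose a positive quotient $Q$ of $M$ with $\delta(Q)=\rho(M)$. Every finitely presented module between $M$ and $Q$ has rank $\rho(M)$. So $\mathcal D\otimes_RM=\mathcal D\otimes_RQ$, and $M\to\mathcal D$ factors through $Q$.

Let $S$ generate $Q$, let $E$ be large and tight over $S$, and take $\mathcal U=\mathcal D$. The cokernel of $\pi_E$ is a quotient of $(\mathcal D\otimes E)/\mathcal DZ(E)$. The pivots show that this space is spanned by $S$. By (4), it therefore has dimension $\rho(M)$ for large $E$. Hence
$$\dim\ker\pi_E\le\rho(M)-\chi(E)\le\dim C.$$
Let $f_l$ be a basis of $C$. The vectors $\Theta(r)f_l$ lie in $\ker\pi_E$, by the computation (8). They are independent, by Lemma 4.6 and the previous step. So they span $\ker\pi_E$, which contains the image of $\tilde\xi$. Mapping $Q$ to $\mathcal D$ shows that $\xi\in\operatorname{im}h$. ∎

### 4.4. Consequences

Let $B=\operatorname{End}_{\mathbb R}(\mathcal D)$, and regard $\mathcal D$ as the subring of left multiplications.

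**Corollary 4.7.** *(a) $H^j(G_i;B)=0$ for $j\ge1$.*

*(b) The map $\operatorname{Der}(F,B)\to B$, $u\mapsto u(r)$, is surjective. Its kernel consists of the inner derivations.*

*(c) The centre of $\mathcal D$ lies in $D_1\cap D_2$.*

*Proof.* (a) By Proposition 3.1(a),
$$H^j(G_i;B)=\operatorname{Ext}^j_{F_i}(\mathcal D,\mathcal D)=\operatorname{Ext}^j_{D_i}(\mathcal D,\mathcal D)=0.$$
This holds for any division algebra containing $D_i$.

(b) As a left module, $\mathcal D$ is a summand of $\operatorname{Hom}_{\mathbb R}(\mathcal D,\mathbb R)$. So $B$ is a summand of the dual of $\mathcal D\otimes\mathcal D$, and is an injective $\mathcal D$-bimodule.

Regard $b\in B$ as the bimodule map $\mathcal D\otimes\mathcal D\to B$ with $1\otimes 1\mapsto b$, and put $u_b=b\circ\Theta$. Then $u_b(r)$ corresponds to $b\circ h$. Since $h$ is injective, every value occurs.

Suppose $u(r)=0$. By (a), after subtracting an inner derivation we have $u=u_b$ for some $b$. Exactness of (3) and injectivity of $B$ give $b=b_1+b_2$, with $b_i$ commuting with $D_i$. Then $u_{b_2}=0$ and $u_{b_1}=[\,\cdot\,,b_1]$.

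(c) By Poincaré duality and Proposition 3.1(a),
$$H^j(G_1;\mathcal D\otimes\mathcal D)=\operatorname{Tor}^{F_1}_{3-j}(\mathcal D,\mathcal D)=0\qquad(j=0,1).$$
By (3), $\operatorname{im}\pi$ therefore has no nonzero $G_1$-invariants.

The elements $x\in\mathcal D$ with $(x\otimes1-1\otimes x,0)\in\operatorname{im}\pi$ form a division subring, which is all of $\mathcal D$ by (8). It follows that $(0,x\otimes1-1\otimes x)\in\operatorname{im}\pi$ too. If $x$ is central, both elements are invariant, hence zero. Finally, $x\otimes1=1\otimes x$ in $\mathcal D\otimes_{D_i}\mathcal D$ forces $x\in D_i$. ∎

## 5. Proof of Theorem A

Take $m,y,z$ from Proposition 2.1. For degree reasons, only three parts of $m$ have output in $\mathcal A_0=F$:

* a product $*$ on $\widehat F$ deforming that of $F$, from weights with $\mu=0$;
* a map $d:\widehat{\mathcal A}_1\to\widehat F$ of positive order, from weights with $\mu=0$;
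* a curvature term $W\in\widehat F$, from weights with $\mu=2$.

The terms with $\mu=0$ form an uncurved $A_\infty$ structure $\bar m$. So $d$ commutes with left and right $\bar m_2$-multiplication by $\widehat F$, and
$$(a*b)*c-a*(b*c)=\pm\, d\,\bar m_3(a,b,c)\qquad(a,b,c\in\widehat F).\tag{9}$$
The $\mu=2$ part of $[m,m]=0$ gives
$$W*a-a*W\in\operatorname{im}d.\tag{10}$$

### Step 1. The leading relation

Suppose $d\ne0$. Then $Y=Y_1\#Y_2$, since $\mathcal A_1=0$ for aspherical $Y$.

Attaching a ball to the separating sphere gives $BG\simeq Y_1\vee Y_2$. Hence $\pi_2Y$ is a free $\mathbb ZG$-module on this sphere, and $\mathcal A_1$ is a free $F$-bimodule on a class $s$ of weight zero.

For an $F$-bimodule $N$, the isomorphism (1) identifies the connecting map
$$\operatorname{Hom}_{F\text{-}F}(\mathcal A_1,N)\to HH^3(F;N),\qquad \ell\mapsto[\ell\circ m^0_3],$$
with the map
$$N=H^3(BG,Y;N)\to H^3(BG;N)=N/[F_1,N]\oplus N/[F_2,N].$$
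Thus both components of $[\ell\circ m_3^0]$ are $\pm\ell(s)$.

Write $d=T^e\ell+\cdots$ with $\ell\neq0$. Then $\ell$ is a bimodule map, so $r=\ell(s)$ is nonzero. Since $\omega$ is injective and $e>0$, the element $r$ is homogeneous of nonzero weight.

**Lemma 5.1.** *The element $r$ satisfies the hypothesis of Theorem 4.1.*

*Proof.* The group $G_i$ acts freely on $G\setminus G_i$ by conjugation. Hence $H^2(G_i;F/F_i)=H_1(G_i;F/F_i)=0$.

Suppose $F_i$ is closed under $*$ below some order $\lambda\le e$. Let $c:F_i\otimes F_i\to F/F_i$ be the coefficient of $T^\lambda$ in the product. Modulo $F_i$, the coefficient of $T^\lambda$ in the associator on $F_i$ is the Hochschild coboundary of $\pm c$.

If $\lambda<e$, then $c$ is a cocycle by (9), and so a coboundary. A linear substitution $\mathrm{id}+T^\lambda\phi$ removes it, without changing the associator up to order $e$. After finitely many such substitutions we reach $\lambda=e$. There (9) shows that $\ell\circ m^0_3$ vanishes in $H^3(G_i;F/F_i)$. That is,
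$$r\in F_i+[F_i,F]\qquad(i=1,2).$$

We have $F=F_1\oplus F_1F_{22}F_1$. Define $\tau:F\to F_{22}\oplus F_{21}$ to be zero on $F_1$, and by $\tau(apa')=pa'a$ for $a,a'\in F_1$ and $p\in F_{22}$. This map kills $F_1+[F_1,F]$, so $\tau(r)=0$.

It follows that $r$ has no $F_{22}$ component. By symmetry, it has no $F_{11}$ component. Therefore $r=c_0+w-\tau(w)$ with $c_0\in\mathbb R$ and $w\in F_{12}$. The image of $r$ in $\mathbb R[\Gamma]$ is $c_0$. Since $r$ has nonzero weight, $c_0=0$. Finally, $\tau:F_{12}\to F_{21}$ is a length-preserving bijection. ∎

If $d\ne0$, let $\mathcal D$ be given by Theorem 4.1. If $d=0$, let $\mathcal D=D_G$. In both cases let $f_0:F\to B=\operatorname{End}_{\mathbb R}(\mathcal D)$ be left multiplication.

By Corollary 4.7(a), $HH^2(F;B)=\bigoplus_iH^2(G_i;B)=0$. Also $H^3(Y;B)=B_G$ is a quotient of $B_{G_1}=H^3(G_1;B)=0$. Hence
$$H^p(Y;B)=0\qquad(p\ge3).\tag{11}$$

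### Step 2. The local system is unobstructed

**Lemma 5.2.** *There is a series of linear maps $f=f_0+\cdots:\widehat F\to\widehat B$ with $f(a*b)=f(a)f(b)$ and $f\circ d=0$.*

*Proof.* Put $d'=T^{-e}d$, or $d'=0$ if $d=0$. We solve $f(a*b)=f(a)f(b)$ and $fd'=0$ by induction on the order. Both equations hold at order zero, because $f_0(r)=0$. Suppose they hold below order $\lambda>0$.

By (9), $f$ maps every associator to a series of order at least $\lambda+e$, or to zero if $d=0$. So the error in multiplicativity at order $\lambda$ is a Hochschild $2$-cocycle. It is exact, and we remove it by changing the coefficient of $T^\lambda$ in $f$.

If $d\ne0$, the coefficient of $T^\lambda$ in $fd'$ is now a bimodule map $\theta:\mathcal A_1\to B$. By Corollary 4.7(b), there is a derivation $u$ with $u(r)=-\theta(s)$. Since $f_0\ell=0$, the composite $u\ell$ is a bimodule map, so $u\ell=-\theta$. Then $f+T^\lambda u$ satisfies both equations up to and including order $\lambda$. ∎

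An *$f$-derivation* is a series $u$ of linear maps $F\to B$, possibly of negative order, such that
$$u(a*b)=u(a)f(b)+f(a)u(b),\qquad u\circ d=0.$$

### Step 3. Discs of Maslov index two

**Lemma 5.3.** *If $Y=Y_1\#Y_2$, then $f(W)=0$, and $u(W)=0$ for every $f$-derivation $u$.*

*Proof.* Suppose first that $d=0$. By (10), a leading coefficient of $W$ would be central in $\mathbb R[G_1*G_2]$, hence a scalar. But its weight has $\mu=2$. So $W=0$.

Now suppose $d\ne0$. The leading coefficient of an $f$-derivation $u$ is a derivation that kills $r$. It is inner by Corollary 4.7(b). By induction on the order, $u=[X,f(\cdot)]$ for a series $X$ of order at least that of $u$. It therefore suffices to show that $f(W)=0$.

Suppose $f(W)$ has a leading coefficient $\zeta\neq0$. By (10), $\zeta$ commutes with $f_0(F)$, and hence with $\mathcal D$.

Let $\phi\in B$ be a right multiplication. Then $[\phi,f(\cdot)]$ is an $f$-derivation of positive order, so it equals $[X,f(\cdot)]$ with $X$ of positive order. Thus $\phi-X$ commutes with $f(W)$, and so $\phi$ commutes with $\zeta$. Since this holds for all $\phi$, the element $\zeta$ lies in $\mathcal D$ and is central there. By Corollary 4.7(c), $\zeta\in D_1\cap D_2$.

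Define $\vartheta(g)=\mu(g)g$ for $g\in G$. This is a derivation of $*$ that preserves $\operatorname{im}d$, and $\vartheta W=2W$. So $f\vartheta=[X,f(\cdot)]$ for some $X=X_0+\cdots\in\widehat B$. Evaluating on $W$ gives
$$[X_0,\zeta]=2\zeta.$$

On the other hand, write $\mu=\mu_1+\mu_2$, where $\mu_i$ vanishes on the other free factor. Correspondingly $\vartheta=\vartheta_1+\vartheta_2$ as derivations of $F$. Since $r$ is homogeneous, $\vartheta_i(r)\in\mathbb Rr$. So $f_0\vartheta_i=[X_i,f_0(\cdot)]$ for some $X_i\in B$.

Now $X_1$ commutes with $D_2$, $X_2$ commutes with $D_1$, and $X_0-X_1-X_2$ commutes with $\mathcal D$. All three therefore commute with $\zeta$. This gives $2\zeta=[X_0,\zeta]=0$, a contradiction. ∎

### Step 4. Displaceability

**Lemma 5.4.** *If $f(W)=0$, then some $f$-derivation $u$ has $u(W)\ne0$.*

*Proof.* Let $\mathcal C^*=CC^*(\mathcal A;B)$ be the Hochschild complex, with its associative cup product. It lies in degrees $\ge0$, and
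$$\mathcal C^0=B,\qquad \mathcal C^1=\operatorname{Hom}(F,B),\qquad \mathcal C^2=\operatorname{Hom}(F\otimes F,B)\oplus\operatorname{Hom}(\mathcal A_1,B).$$

Extend $f$ by zero on $\mathcal A_{>0}$. Since $f(W)=0$, it is a strict morphism from $(\widehat{\mathcal A},m)$ to $\widehat B$. Thus $m$ and $f$ define a Hochschild differential $\partial$ that makes $\widehat{\mathcal C}$ a $\mathbb Z/2$-graded dg algebra, and $\partial(f\circ y)=f\circ z$. Every term of $\partial$ raises degree by at most one. By (1), its order zero part $\partial_0$ computes $H^*(Y;B)$.

By Proposition 2.1(4), the cocycle $f\circ z$ is invertible. So $1=\partial u$ for an odd series $u$, possibly of negative order.

Take the least exponent at which $u$ has components of degree $\geq3$. They are $\partial_0$-closed, since the earlier terms of $u$ contribute to $\partial u$ only in degrees $\le2$. By (11), we can remove them by subtracting a $\partial$-boundary. By induction on the order, we may assume that all coefficients of $u$ lie in $\mathcal C^1$.

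The degree two part of $\partial u=1$ now says that $u$ is an $f$-derivation. The degree zero part says that $u(W)=\pm1$. ∎

### Conclusion

Lemmas 5.3 and 5.4 rule out $Y=Y_1\#Y_2$. So $Y=Y_1$ and $d=0$, and Lemma 5.4 gives $W\ne0$. By (10), the leading coefficient of $W$ is central in $\mathbb RG$. Its support therefore contains an element $g$ with finitely many conjugates and $\mu(g)=2$.

We finish as in [F, D]. Let $K=\ker(\mu/2:G\to\mathbb Z)$. The centralizer of $g$ has finite index in $G$, and it equals $\langle g\rangle\times K'$ with $K'$ of finite index in $K$. So $K$ is finitely generated. By Stallings' fibration theorem, $Y$ fibres over the circle with fibre a closed orientable surface $\Sigma$ of positive genus, and $\pi_1\Sigma=K$.

Conjugation by $g$ fixes $K'$. Roots in $K$ are unique, so it fixes all of $K$. The monodromy is therefore isotopic to the identity, and $Y\cong S^1\times\Sigma$. This proves Theorem A. ∎

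For Corollary B, the existence statements are those of [EEMS]. The non-existence statements follow from Theorem A and uniqueness of the prime decomposition, because for $g\geq1$ the manifold $S^1\times\Sigma_g$ is not hyperbolic and has $b_1\geq3$.
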